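# Distributed Construction of Optimal-Size Routing Schemes for Planar and Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study compact routing with stretch $1+\epsilon$ in weighted graphs that exclude a fixed minor. For every fixed $\epsilon>0$, we construct a scheme whose tables, labels and headers have $O(\log n)$ bits if the scheme may number the ports, and $O(\log^2 n/\log\log n)$ bits if the ports are fixed. Both bounds are tight, already for trees. The construction is deterministic. It takes $\tilde O(HD)$ rounds in CONGEST, where $HD$ is the hop diameter, and polylogarithmic time with near-linear work in the PRAM. It also runs in polylogarithmic time in HYBRID, with high probability. The main ingredients are a separator-free decomposition of constant depth and a way to route in logarithmically many forests at once with a constant number of table bits per forest.

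## 1 Introduction

A routing scheme tells each node of a network where to forward a packet. It does so through a table stored at the node and a label that describes the target. One wants short tables and labels, and a small *stretch*, the worst ratio between the length of a route and the distance it covers. In a large network, the nodes should also be able to compute the scheme themselves.

In general graphs, constant stretch requires tables of polynomial size, and the distributed construction takes polynomially many rounds in both CONGEST and HYBRID [LP13, EN18, KS22]. Planar graphs behave much better. Thorup [Tho04] obtained stretch $1+\epsilon$ with $O(\epsilon^{-1}\log^2 n)$ bits. Abraham and Gavoille [AG06] extended polylogarithmic size to minor-free graphs; see also [ES25]. These constructions are sequential.

Dou, Götte, Hillebrandt, Scheideler and Werthmann [DGH+23] gave a randomized distributed construction for planar graphs. It uses $O(\epsilon^{-1}\log^5 n)$ bits and $\tilde O(\epsilon^{-3}HD)$ rounds. Götte's thesis [Göt25] bases this approach on the weak separators of [DGH+25], which exist in all minor-free graphs. Recent work also speeds up distributed distance computations in planar networks [LTY26, Sen26].

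These routing schemes all recurse on separators, which costs a logarithmic factor beyond routing in one tree. Tree covers of constant size avoid the recursion [CCL+23, CCL+24], but their trees are not subgraphs of the network, so packets cannot follow them. Routing with $O(\log n)$ bits is known for doubling graphs [CCL+25]. To our knowledge, no scheme with stretch $1+\epsilon$ and $o(\log^2 n)$ bits was known for weighted planar graphs, even with sequential preprocessing. This raises the question:

*Can a minor-free network route with stretch $1+\epsilon$ using asymptotically no more memory than a tree, and can it compute such a scheme in $\tilde O(HD)$ rounds?*

We answer both parts affirmatively for every fixed $\epsilon$.

### 1.1 Model(s)

Throughout, $G=(V,E,w)$ is a connected $K_r$-minor-free graph for a fixed $r\ge3$. Its $n$ nodes have unique $O(\log n)$-bit identifiers. Weights are integers in $[1,W]$ with $W\le n^{O(1)}$. Hidden constants may depend on $r$ and on this exponent, but not on $\epsilon$. We write $d$ for distance and $B(v,\rho)$ for a closed ball, and logarithms are binary.

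We assume that $\epsilon\le 1$ is a power of two. We also assume $\epsilon\ge n^{-O(1)}$, because stretch $1+1/(nW)$ already means exact routing.

**Routing.** The source computes a packet header from its table and the target's label. Each visited node uses only its table and the header. It either accepts the packet, or updates the header and chooses an outgoing port. In the *fixed-port* model, the $O(\log n)$-bit port numbers are part of the input; they may, for instance, be the identifiers of the neighbors. In the *designer-port* model, the scheme numbers the ports of each node $x$ from $1$ to $\deg(x)$. The *size* of a scheme is the maximum length of a table, label or header.

**CONGEST and PRAM.** In CONGEST, each edge carries $O(\log n)$ bits per synchronous round. In the CRCW PRAM, processors share a memory that holds the adjacency lists. We say that an algorithm has *cost* $t$ if it takes $\tilde O(t\cdot HD)$ rounds in CONGEST and $\tilde O(t)$ time on a PRAM with $n$ processors.

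**HYBRID.** Here each node may additionally exchange $O(\log^2 n)$ bits per round with arbitrary nodes. On graphs of bounded arboricity, such a network simulates an $n$-processor PRAM with polylogarithmic slowdown, with high probability (w.h.p.) [FHS20]. Cost $t$ therefore also gives $\tilde O(t)$ rounds in HYBRID, w.h.p.

## 2 Our Contribution & Structure of this Paper

**Theorem 1.** *A deterministic algorithm of cost $\epsilon^{-(r+1)}$ computes a routing scheme for $G$ with stretch $1+\epsilon$. Its size is*

- *$O\big(\epsilon^{-(r-1)}\log^2(2/\epsilon)\cdot\log n\big)$ in the designer-port model, and*
- *$O\big(\epsilon^{-(r-1)}\log(2/\epsilon)\cdot\log^2 n/\log\log n\big)$ in the fixed-port model.*

*The labels of two nodes also determine their distance up to a factor $1+\epsilon$.*

For planar graphs, a variant is linear in $1/\epsilon$ up to logarithmic factors. It improves the size bound of [DGH+23] for every $\epsilon$ at the same cost.

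**Theorem 2.** *Let $G$ be planar and $\Lambda=\log(\epsilon^{-1}\log n)$. An algorithm of cost $\epsilon^{-3}$ computes, w.h.p., a scheme with stretch $1+\epsilon$. Its size is $O(\epsilon^{-1}\Lambda^2\log^2 n)$ with designer ports and $O(\epsilon^{-1}\Lambda\log^3 n/\log\log n)$ with fixed ports. Both bounds are $O(\epsilon^{-1}\log^4 n)$.*

The dependence on $n$ in Theorem 1 is optimal. Labels must be distinct, so they need $\Omega(\log n)$ bits. For fixed ports, we adapt the lower bound of Fraigniaud and Gavoille [FG02] for exact routing in trees.

**Theorem 3.** *Every fixed-port scheme with stretch at most $2$ for $n$-node trees with weights in $[1,n]$ needs tables or labels of $\Omega(\log^2 n/\log\log n)$ bits, regardless of its header size.*

Our packets rewrite their headers along the way, and our bounds rely on this. For very small $\epsilon$, Thorup's sequential scheme remains smaller than ours.

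Section 3 collects the tools. Section 4 presents a decomposition of depth $r-1$, and Section 5 turns it into a tree cover with $O(\epsilon^{-(r-1)})$ forests per distance scale. Treating each forest separately would take $\Theta(\log n)$ bits on each of $\Theta(\log n)$ scales. Section 6 reduces this to an amortized constant number of bits per forest when $\epsilon$ is fixed and we may number the ports. The appendices prove Lemma 6 and Theorem 3.

## 3 Useful Tools & Techniques

**Aggregation.** We use the following standard consequences of the minor aggregation framework.

**Lemma 4** ([GH21, GZ22, RGH+22]). *The following tasks, on values of $\tilde O(1)$ bits, have deterministic algorithms of cost $1$:*

1. *exchanging values across all edges, and sorting or summing the values at each node;*
2. *finding the components of a subgraph and aggregating over each of them;*
3. *aggregating over the ancestors, or the descendants, of every node in a rooted forest.*

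Every subgraph of $G$ has bounded average degree. Repeatedly removing all nodes of small degree therefore orients the edges with out-degree $O(1)$ in $O(\log n)$ rounds [BE10].

**Approximate shortest paths.** The *depth* $\operatorname{dep}_T(x)$ of a node in a rooted tree $T$ is its weighted distance from the root.

**Lemma 5** ([RGH+22]). *Given polynomially bounded nonnegative integer weights, a source set $S$ and $\xi\in(0,1]$, a deterministic algorithm of cost $\xi^{-2}$ computes a spanning forest rooted at $S$ in which each node $x$ has depth at most $(1+\xi)d(S,x)$.*

One call handles many node-disjoint subgraphs whose components all contain a source: give all other edges a huge weight and make all other nodes sources. A source can also start at a nonnegative offset. We simply move it to a new pendant node, which creates no $K_r$ minor.

**Potentials.** Approximate distances of adjacent nodes may differ by much more than the weight of their edge. We need a better behaved substitute. Put $\theta=1+1/r$.

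Let $H$ be a connected subgraph and $\emptyset\ne S\subseteq V(H)$. A *potential for $S$ in $H$* is a function $\phi\ge0$ that vanishes on $S$, together with a neighbor $p(x)$ in $H$ for each $x\notin S$, called its parent, such that

- **(P1)** $\phi(x)\ge\phi(p(x))+w(x,p(x))$ for all $x\notin S$;
- **(P2)** $|\phi(x)-\phi(y)|\le\theta\, d_H(x,y)$ for all $x,y$.

By (P1), following parents from $x$ leads to $S$. Each part of this *root path* is no longer than the drop of $\phi$ along it.

**Lemma 6.** *Potentials in node-disjoint connected subgraphs can be computed simultaneously and deterministically at cost $1$.*

This is the smoothing technique of Rozhoň, Haeupler, Martinsson, Grunau and Zuzic [RHM+23]. Appendix A proves the version we need.

**Path separators.** The next lemma is used only for Theorem 2. A deterministic CONGEST algorithm for such separators appears in [JMR25].

**Lemma 7** ([GP17, LP19, KTT93]; see [DGH+23]). *Given node-disjoint connected subgraphs of a planar network, each with a spanning tree, one can find at cost $1$, w.h.p., a path in each tree whose removal leaves components with at most a fixed fraction $c<1$ of the subgraph's nodes.*

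## 4 Ring Decompositions (on Minor-Free Graphs)

Our decomposition combines the annulus chopping of Klein, Plotkin and Rao [KPR93] with the clique models of cop decompositions [AGG+14]. Related structures of constant overlap are known from sequential constructions [CCL+24, BP25]. Our recursion has depth only $r-1$, because we try all positions of the inner boundary of an annulus at a fine granularity.

A node set $X$ is *$\Delta$-small* if $G[X]$ is connected and has weighted diameter at most $\Delta$.

A *layer* is a collection of node-disjoint connected induced subgraphs, called *pieces*. Each piece $H$ has a potential $\psi$ for a single root node. It also has a *skeleton* $S_H$, which is the union of at most $r$ root paths of $\psi$. The layer *$\delta$-catches* $X$ if one of its pieces satisfies $X\subseteq V(H)$ and $d_H(X,S_H)\le\delta$.

**Theorem 8.** *For $0<\delta\le\Delta$, one can deterministically compute $O(r\Delta/\delta)^{r-2}$ layers, at cost $1$ each, such that every $\Delta$-small set is $\delta$-caught by one of them.*

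Put $\gamma=\delta/(2r)$ and $M=\lceil6\Delta/\gamma\rceil+1$. A piece $H$ of *level* $j$ comes with connected node sets $A_1,\dots,A_{j-1}$, its *walls*. We maintain that $A_1,\dots,A_{j-1},V(H)$ are pairwise disjoint and pairwise adjacent. They form a $K_j$ minor, so no piece has level $r$.

The only piece of level $1$ is $G$. A piece $H$ of level $j$ is processed as follows.

1. **Build the skeleton.** Pick a root and compute a potential $\psi$ for it. For each wall, pick a node of $H$ adjacent to that wall. Let $S_H$ consist of the root and the root paths of these nodes.
2. **Form rings.** Compute a potential $\phi$ for $S_H$ in $H$. For each integer $k\ge0$, let
$$A^k=\{x\in H:\phi(x)\le k\gamma\},\qquad R^k=\{x\in H:k\gamma<\phi(x)\le(k+M)\gamma\}.$$
3. **Recurse.** Each component of $G[R^k]$ that is adjacent to all of $A_1,\dots,A_{j-1},A^k$ becomes a piece of level $j+1$ with these walls.

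The set $A^k$ contains the connected set $S_H$ and is closed under taking parents. Hence it is connected and adjacent to every old wall, and the invariant is preserved.

*Proof of Theorem 8.* Give each piece the sequence of residues $k\bmod M$ that led to it. Rings of one piece with equal residues are disjoint. So the pieces with a given sequence form a layer, and there are at most $\sum_{j=1}^{r-1}M^{j-1}\le2M^{r-2}$ layers. Each node remembers which walls of its piece it is adjacent to. With this information, Lemmas 4 and 6 produce and process a layer at cost $1$.

Now fix a $\Delta$-small set $X$. Let $y_0=0$ and $y_j=\theta y_{j-1}+\gamma$. Then $y_j=r\gamma(\theta^j-1)\le\delta$ for $j\le r$. Call a level-$j$ piece $H$ *tight* if it contains $X$ and if, for each wall, it contains a path of length at most $y_{j-1}$ from $X$ to a neighbor of that wall. The piece $G$ is tight.

We show that a tight piece $H$ either catches $X$ or has a tight child. Since no piece has level $r$, this proves the theorem.

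Let $z$ minimize $\phi$ on $X$. If $\phi(z)\le\theta y_{j-1}$, then $d_H(X,S_H)\le\phi(z)\le\delta$ by (P1), and we are done. Otherwise, choose $k\ge0$ with
$$k\gamma<\phi(z)-\theta y_{j-1}\le(k+1)\gamma .$$
Let $x$ lie in $X$ or on one of the paths to the walls. By (P2),
$$k\gamma<\phi(z)-\theta y_{j-1}\le\phi(x)\le\phi(z)+\theta(\Delta+y_{j-1})\le(k+1)\gamma+6\Delta\le(k+M)\gamma .$$
Thus $X$ and all these paths lie in one component $H'$ of $G[R^k]$.

Follow the root path of $z$ under $\phi$ up to its last node outside $A^k$. This path lies in $H'$ and ends at a neighbor of $A^k$. By (P1), its length is at most $\phi(z)-k\gamma\le y_j$. Hence $H'$ is a tight piece of level $j+1$. ∎

## 5 An Efficient Algorithm for $(\epsilon,\Delta)$-additive Tree Covers

We strengthen the additive covers of [DGH+23] so that they serve small sets as well as pairs.

**Definition 9.** A rooted subtree $T$ of $G$ *serves* a $\Delta$-small set $X$ if it contains $X$ and, for some $z\in X$,
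$$\operatorname{dep}_T(x)\le d_{G[X]}(z,x)+\epsilon\Delta\qquad\text{for all }x\in X.$$
An *$(\epsilon,\Delta)$-cover* is a family of rooted forests in $G$, each of depth at most $2\Delta$, such that every $\Delta$-small set is served by one of their trees.

**Theorem 10.** *An $(\epsilon,\Delta)$-cover with $O(r/\epsilon)^{r-1}$ forests can be computed deterministically at cost $\epsilon^{-(r+1)}$. If $G$ is planar, one with $O(\epsilon^{-1}\log n)$ forests can be computed w.h.p. at cost $\epsilon^{-3}$.*

*Proof.* Let $\delta=\epsilon\Delta/8$. We first turn a single layer into $O(r/\epsilon)$ forests that serve all $\Delta$-small sets it $\delta$-catches. As in [Tho04], we place portals on the skeleton. Handle one skeleton path $Q$ per piece at a time.

1. **Place portals.** Bucket $k$ consists of the nodes of $Q$ with $k\delta\le\psi<(k+1)\delta$. In each nonempty bucket, the node of least potential is a *portal*. By (P1), it is within distance $\delta$ in $H$ of its whole bucket.
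2. **Color portals.** Give the portal of bucket $k$ the color $k\bmod(8\Delta/\delta+1)$. Two portals of one color differ in potential by more than $8\Delta$. By (P2), their distance in $H$ exceeds $4\Delta$.
3. **Grow trees.** For each color, compute a $(1+\epsilon/2)$-approximate shortest path forest from its portals inside each piece that has one. Truncate the forest at depth $2\Delta$.

Each forest has cost $\epsilon^{-2}$. Suppose $H$ catches $X$. Then $d_H(z,h)\le2\delta$ for some $z\in X$ and some portal $h$. In the forest for the color of $h$, every $x\in X$ has depth at most
$$(1+\epsilon/2)\big(d_{G[X]}(z,x)+2\delta\big)\le d_{G[X]}(z,x)+\epsilon\Delta\le2\Delta .$$
Both $h$ and the root of $x$ are within distance $2\Delta$ of $x$ in $H$, so they coincide. The tree of $h$ therefore serves $X$. Applying this to the layers of Theorem 8 gives the first claim.

For planar $G$, we use different layers, starting with the single piece $G$. In each piece, compute a potential for a root and apply Lemma 7 to its parent tree. Take two root paths that contain the separator as the skeleton. The components left after deleting the skeletons form the next layer. No node remains after $O(\log n)$ layers. A connected set stays inside one piece until it first meets a skeleton, and that layer catches it. ∎

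## 6 Efficient Computation of the Routing Scheme

Let $\Delta_i=2^i$ and $L=\lceil\log(2nW)\rceil$. For each *scale* $i\in\{0,\dots,L\}$, we compute two covers with Theorem 10: a *fine* $(\epsilon,\Delta_i)$-cover, and a *coarse* $(1,\Delta_i)$-cover with $O(1)$ forests.

Let $\kappa$ bound the number of forests per scale, so there are at most $m=\kappa(L+1)$ forests in total. Number them in order of scale. In this section, put
$$\Lambda=\log(2\kappa/\epsilon),\qquad \tau=\begin{cases}\Lambda&\text{for designer ports,}\\ \log n/\log\log n&\text{for fixed ports.}\end{cases}$$

**Theorem 11.** *Given these covers, a deterministic algorithm of cost $\kappa$ computes a scheme with stretch $1+32\epsilon$ and size $O(\kappa\Lambda\tau\log n)$. Two labels determine the distance between their nodes up to the same factor.*

Theorems 1 and 2 follow by inserting the two bounds of Theorem 10 and replacing $\epsilon$ by $\epsilon/32$.

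### 6.1 Stage 1: Select a Hierarchy of Trees for Each Node

Define $s\ge4$ by $2^s=16/\epsilon$, and write $b_j(v)=|B(v,2^j)|$. For $-s\le i<0$, let scale $i$ consist of one coarse forest of isolated nodes.

For each node $v$ and scale $i$, we define a coarse tree $T_i(v)$ and call its root $v_i$. For $i<0$, let $T_i(v)=\{v\}$. For $i\ge0$, say that $v$ *records* a scale-$i$ tree $T$ if
$$v\in T,\qquad v_{i-s}\in T,\qquad |T|\ge|T_{i-s}(v)|,$$
where $|T|$ counts nodes. Let $T_i(v)$ be a largest coarse tree of scale $i$ that $v$ records.

**Lemma 12.**

1. *Every scale-$i$ tree containing $v$ lies in $B(v,4\Delta_i)$.*
2. *For $i\ge0$, the node $v$ records every scale-$i$ tree that contains $B(v,4\Delta_{i-s})$.*
3. *The tree $T_i(v)$ exists, and $|T_i(v)|\ge b_{i-1}(v)$.*

*Proof.* Item 1 follows from the depth bound. We prove the other items by induction on $i$; item 3 is trivial for $i<0$. A tree as in item 2 contains all of $T_{i-s}(v)$ by item 1, so it is recorded. The ball $B(v,\Delta_i/2)$ is $\Delta_i$-small, so some coarse tree contains it. That tree is recorded by item 2, which gives item 3. ∎

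In the forests of scale $i$, we give each node $y$ the *mass*
$$\mu_i(y)=1+\sum\{|T|: T\text{ is a tree of scale }i-s\text{ with root }y\}.$$
Let $\mu_i(T)$ be the total mass of a scale-$i$ tree $T$. If $v\in T$, then $T$ and all scale-$(i-s)$ trees rooted in $T$ lie in $B(v,8\Delta_i)$. Each node lies in at most $\kappa$ trees of one scale, so
$$\mu_i(T)\le(\kappa+1)\,b_{i+3}(v).\tag{1}$$

### 6.2 Stage 2: Route in All Trees at Once

**Lemma 13.** *At cost $\kappa$, one can compute a table of $O(\kappa\Lambda\tau\log n)$ bits for every node, and a* code *for every node $v$ in every tree $T$, as follows. If $T$ has scale $i\ge0$, the code has length*
$$O\Big(\tau\Big(1+\log\frac{\mu_i(T)}{\mu_i(v)}\Big)\Big).$$
*A packet that knows the number of the forest can move from any node of $T$ to the root. Given the code of $v$, it can move from the root to $v$. Each such trip exceeds the length of the tree path by at most $\epsilon\Delta_i$ and uses $O(\log n)$ further header bits.*

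In particular, distinct nodes of a tree have distinct codes.

We start from heavy-path routing [TZ01, FG01]. The difficulty is that a node cannot afford even one port number per forest. A packet will therefore fetch some port numbers from very close neighbors, and pick up the others in advance along its route.

*Proof.* In each tree, let $\sigma(x)$ be the mass of the subtree of $x$. Order the children of each node by decreasing $\sigma$. The edge to the first child is *heavy*, and the other edges are *light*. Put $g=\lceil\sqrt{\log n}\,\rceil$.

**Step 1: Storing data on edges.** Orient $G$ with out-degree $O(1)$. The tail of an edge stores the edge's data, its own port for the edge, and the identifier of the head. This increases tables by a constant factor.

A packet that crosses an edge $e$ can read its data. It does so before leaving if it starts at the tail. Otherwise it does so on arrival, using the identifier of the previous node. It can also read the data and return, traveling at most $2w(e)$.

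Entries of variable length are self-delimiting. Bit vectors of length $O(m)$ indicate which forests have entries.

**Step 2: Addresses on heavy paths.** Let $x_0,x_1,\dots$ be a maximal heavy path, listed from the top. Let $\ell(x_j)$ be the mass of $x_j$ plus the masses of the subtrees of its light children. Then $\sum_j\ell(x_j)=\sigma(x_0)$. Define
$$\alpha_0=0,\qquad\alpha_j=\Big\lceil\log\frac{\sigma(x_0)}{\ell(x_j)}\Big\rceil\ \ (j\ge1),\qquad\beta_j=\min_t\big(\alpha_t+|t-j|\big).$$
We have $\beta_0=0$, $|\beta_{j+1}-\beta_j|\le1$, and
$$\sum_j2^{-\beta_j}\le3\sum_t2^{-\alpha_t}\le6 .$$
The *address* of $x_j$ consists of $\beta_j$ and the position of $x_j$ among the at most $6\cdot2^{\beta_j}$ path nodes with this value. It has $O(1+\log(\sigma(x_0)/\ell(x_j)))$ bits.

For each forest, a node stores the increment $\beta_{j+1}-\beta_j$ and whether it is a root. This takes $O(m)$ bits in total. A packet that descends from $x_0$ tracks $\beta$ and counts, so it recognizes any given address.

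**Step 3: Short names for ports.** For an edge $e$ at $x$, let $q_x(e)$ be the least $q$ such that $e$ leads to the $q$-th child of $x$ in some forest. Parent edges count as $q=0$, and unused edges as $q=\infty$.

With designer ports, number the $g$ shortest edges at $x$ first, and then the others by increasing $q_x$. The port of $e$ is then at most $g+m(q_x(e)+1)$.

Put $\lambda=\log m$ for designer ports and $\lambda=\log n$ for fixed ports. In both models, $\lambda=O(\tau\log\log n)$, and the port of $e$ has $O(\lambda+\log(q_x(e)+1))$ bits. The ports of the $g$ shortest edges have $O(\lambda)$ bits.

Each forest defines two *flows*. One leaves each node toward its parent, and the other toward its first child. Node $x$ stores the ports of two lists, in $O(g\lambda)$ bits:

- its at most $g$ shortest edges $e_1,e_2,\dots$, by increasing weight;
- the at most $g$ edges through which the most flows leave $x$, by decreasing use, omitting edges that no flow uses.

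The *rank* $\rho$ of an edge at $x$ is its best position in these lists, or $g+1$ if it appears in neither. The *name* of a listed edge is the list together with that position, which takes $O(\log 2\rho)$ bits. The name of any other edge is its port number. Since there are at most $2m$ flows,
$$\text{at most }2m/\rho\text{ flows leave }x\text{ through an edge of rank }\rho.\tag{2}$$

**Step 4: Looking up names.** Fix a node $x$ and a forest $F$ of scale $i$. Let $k$ be the number of edges at $x$ of weight at most $2\Delta_i$, capped at $g$. If $k=0$, nothing needs to be stored. If $k<g$, every edge of $F$ at $x$ has rank at most $k$.

The *directory* of $(x,F)$ holds the names of the edges to the parent and to the first $\lceil\sqrt k\rceil$ children. It always has $O(\sqrt g\,\lambda)$ bits, and only $O(k)$ bits if $k<g$.

Let $\eta=\Theta(\epsilon/\log^2n)$ be a sufficiently small power of two. If $w(e_k)>\eta\Delta_i$, the directory is stored at $x$. Otherwise, it is stored on the edge $e_t$, where $1\le t\le k$ and $t$ is congruent to the number of $F$ modulo $k$. Node $x$ stores $\lceil\log w(e_t)\rceil$ for all $t\le g$, which determines both $k$ and the location. Hence a *lookup* in the directory requires a detour of length at most $2\eta\Delta_i$.

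We bound the space. For each value of $k$, only $O(\log(1/\eta))$ scales satisfy $\eta\Delta_i<w(e_k)\le2\Delta_i$. The directories stored at $x$ thus take
$$O\big(g\cdot\kappa\log(1/\eta)\cdot\sqrt g\,\lambda\big)=O\big(\kappa\Lambda\tau\log^{3/4}n\,(\log\log n)^2\big)=O(\kappa\Lambda\tau\log n)$$
bits.

The value $k$ is monotone in the scale. So the $m_k$ forests with a given value $k$ have consecutive numbers, and an edge receives at most $m_k/k+1$ of their directories from $x$. The directories on an edge therefore take
$$O\Big(\sum_{k<g}(m_k+k)+(m/g+1)\sqrt g\,\lambda\Big)=O(\kappa\tau\log n)$$
bits.

**Step 5: Following a flow with few lookups.** A lookup at every hop would be too expensive. We use (2): an edge with a long name carries few flows, so it has room for information about their later steps.

The *class* of a step along a flow is $\lfloor\log\rho\rfloor$, where $\rho$ is the rank of its edge at the node being left. The largest possible class is $c^*=\lfloor\log(g+1)\rfloor$. A name of class $c<c^*$ has $O(c+1)$ bits, and a name of class $c^*$ has $O(\lambda)$ bits.

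For a flow $f$ and a node $x$, consider the first step of class at least $c$ on $f$, starting from $x$. Let $R_c(f,x)$ be the name of this step if it exists and has class exactly $c$. Otherwise, let $R_c(f,x)=\bot$. If the next step $x\to y$ has class $c$, then:

- $R_{c'}(f,x)=\bot$ for $c'<c$, and $R_c(f,x)$ names this step;
- $R_{c'}(f,y)=R_{c'}(f,x)$ for $c'>c$.

We store $R_0(f,y),\dots,R_c(f,y)$ on the edge of this step. By (2), one direction of an edge needs
$$O\big(m2^{-c}(c+1)^2+m\lambda/g\big)=O(\kappa\tau\log n)$$
bits. The second term arises only for $c=c^*$.

A packet that follows $f$ carries $R_0,\dots,R_h$ for its current node, starting with $h=-1$. If one of these values differs from $\bot$, the lowest such value names the next step. Otherwise, the next step has class greater than $h$, and the packet looks up its name.

While taking a step of class $c$, the packet copies the new values $R_0,\dots,R_c$ from the edge. It keeps the higher values and replaces $h$ by $\max(h,c)$. Every lookup increases $h$. Following a flow for any number of steps therefore takes at most $c^*+1$ lookups.

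**Step 6: Codes.** The code of $v$ has one entry for each light edge on the path from the root to $v$, and it ends with the address of $v$.

Consider a light edge from $x$ to its $q$-th child $y$. Let $x_0$ be the top of the heavy path of $x$, and let $k$ be as in Step 4. The entry starts with the address of $x$. If $q\le\lceil\sqrt k\rceil$, it continues with $q$, and the packet finds the edge by a lookup. Otherwise, it continues with the name of the edge.

This second part has $O(\tau\log q)$ bits in every case:

- The number $q$ takes $O(\log q)$ bits.
- If a name is used and $k<g$, the edge has rank at most $k<q^2$.
- If a name is used and $k=g$, then $\log q=\Omega(\log\log n)$, and the name has $O(\lambda+\log q)$ bits.

Both $q\ge2$ and $\sigma(x_0)/\ell(x)$ are at most $\sigma(x_0)/\sigma(y)$. The entry thus has $O(\tau\log(\sigma(x_0)/\sigma(y)))$ bits. These bounds telescope, because $y$ is the top of the next heavy path. Together with $\ell(v)\ge\mu_i(v)$ for the final address, this gives the claimed code length.

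An upward trip follows a single flow. A downward trip uses $O(\log n)$ light edges, since each at least halves $\sigma$, and follows a flow between them. Either trip makes $O(\log^2n)$ lookups. By the choice of $\eta$, the detours total at most $\epsilon\Delta_i$. The values $R_c$, the counters and a pending read request fit into $O(\log n)$ bits.

**Step 7: Construction.** We apply Lemma 4 a polylogarithmic number of times per forest. The values $\sigma$ are subtree sums. The values $\beta$ come from prefix and suffix minima along heavy paths, and the addresses from prefix sums with $O(\log n)$ counters.

Each node then computes its ports, ranks, names and directories by sorting. Each $R_c$ is read from a nearest marked ancestor, or a nearest marked descendant on a heavy path. Each node obtains its code by collecting the $O(\log n)$ entries on its root path. Finally, each edge passes its $\tilde O(\kappa)$ bits to its tail. The total cost is $\kappa$. ∎

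### 6.3 Stage 3: Combine the Trees

Write $\widehat{\operatorname{dep}}_T$ for the depth in a scale-$i$ tree $T$, rounded up to a multiple of $\epsilon\Delta_i$. The label of $v$ contains its identifier. For every scale $i\ge0$ and every scale-$i$ tree $T$ recorded by $v$, it also contains:

1. the position of the forest of $T$ within its scale, and whether $T=T_i(v)$;
2. the values $\widehat{\operatorname{dep}}_T(v)$ and $\widehat{\operatorname{dep}}_T(v_{i-s})$;
3. the code of $v_{i-s}$ in $T$;
4. a description of the root of $T$. If $i>L-s$, this is its identifier. Otherwise, it is its code in each coarse tree of scale $i+s$ that contains it and is recorded by $v$.

The table of $v$ consists of its label and its table from Lemma 13.

**Lemma 14.** *Every label has $O(\kappa\Lambda\tau\log n)$ bits.*

*Proof.* Items 1 and 2 take $O(\Lambda)$ bits per tree. The identifiers take $O(\kappa s\log n)$ bits in total.

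Each scale $i$ contributes $O(\kappa)$ codes. Every node coded in item 3 or 4 has mass at least $|T_{i-s}(v)|\ge b_{i-s-1}(v)$ in the tree used for the code. By (1), that tree has mass at most $(\kappa+1)b_{i+s+3}(v)$. By Lemma 13, each code has
$$O\Big(\tau\Big(\Lambda+\log\frac{b_{i+s+3}(v)}{b_{i-s-1}(v)}\Big)\Big)$$
bits. Summed over $i$, the logarithms telescope to at most $(2s+4)\log n$. The claim follows from $s=O(\Lambda)$ and $L=O(\log n)$. ∎

**Lemma 15.** *The labels of $u$ and $v$ determine the forests in which both nodes record the same tree.*

*Proof.* We use downward induction on the scale $i$. Suppose $u$ and $v$ record trees $T_u$ and $T_v$ in the same forest. For $i>L-s$, compare the identifiers of the roots.

For $i\le L-s$, we claim that $T_u=T_v$ exactly when some coarse tree of scale $i+s$, recorded by both nodes, contains the two roots and gives them the same code. This condition can be tested by induction. It is sufficient because codes within a tree are distinct.

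Conversely, let $T_u=T_v$, so that $d(u,v)\le4\Delta_i$. Some coarse tree of scale $i+s$ contains $B(u,\Delta_{i+s}/2)$. Since $s\ge4$, this ball contains both $B(u,4\Delta_i)$ and $B(v,4\Delta_i)$. By Lemma 12, both nodes record this coarse tree, and it contains the common root. ∎

To route from $u$ to $v\neq u$, the source proceeds as follows.

1. **Choose a tree.** Among the trees recorded by both nodes, choose a tree $T$, say of scale $i$, that minimizes
$$E(T)=\widehat{\operatorname{dep}}_T(u)+\widehat{\operatorname{dep}}_T(v_{i-s})+3\epsilon\Delta_i .$$
2. **Cross it.** Move up to the root of $T$, and then down to $v_{i-s}$.
3. **Descend through the scales.** For $j=i-s,i-2s,\dots$, as long as $j\ge0$, move down in $T_j(v)$ from its root $v_j$ to $v_{j-s}$.

The header carries the label of $v$, which contains all required codes. The packet ends at $v$, because $v_j=v$ for $j<0$.

*Proof of Theorem 11.* The detours in step 2 total at most $2\epsilon\Delta_i$. Each trip in step 3 has length at most $3\Delta_j$, so these trips total at most $6\Delta_{i-s}\le\epsilon\Delta_i$. The route thus has length at most $E(T)$, and in particular $E(T)\ge d(u,v)$. It remains to find a common recorded tree with small $E(T)$.

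Let $P$ be a shortest $u$–$v$ path, and let $d$ be its length. Choose $i\le L$ with $2d\le\Delta_i<4d$, and put $\rho=4\Delta_{i-s}=\epsilon\Delta_i/4$. The set
$$X=V(P)\cup B(u,\rho)\cup B(v,\rho)$$
is $\Delta_i$-small, so a fine tree $T$ serves it with some $z\in X$. By Lemma 12, both nodes record $T$, and $v_{i-s}\in B(v,\rho)$. Within $G[X]$, the node $z$ has distance at most $\rho$ from $P$. Therefore
$$\operatorname{dep}_T(u)+\operatorname{dep}_T(v_{i-s})\le d+3\rho+2\epsilon\Delta_i\le d+3\epsilon\Delta_i .$$
After rounding, $E(T)\le d+8\epsilon\Delta_i\le(1+32\epsilon)d$. This proves the stretch bound and the distance estimate. The size bound follows from Lemmas 13 and 14.

Finally, we construct the labels. Aggregation gives the size and root of every tree, and hence all masses. We then apply Lemma 13.

Consider each pair of forests at scales $i$ and $i+s$ of which at least one is coarse. Every root of the lower forest broadcasts three items within its own tree: the identifier of its root, its depth, and its code in the upper forest, if it belongs to that forest. This takes $O(\kappa)$ broadcasts per scale. Each node can then determine its recorded trees in order of increasing scale and assemble its label. ∎

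## 7 Outlook & Future Work

For fixed $\epsilon$ and $r$, our results settle the size of routing schemes with stretch $1+\epsilon$ in both port models. They do not settle the joint dependence on $\epsilon$ and $n$. For planar graphs with designer ports, we obtain roughly $\min(\epsilon^{-4}\log n,\ \epsilon^{-1}\log^2n)$ bits, and we do not know whether $O(\epsilon^{-1}\log n)$ is possible. By Theorem 11, a cover with $O(1/\epsilon)$ forests would achieve this up to a factor $O(\log^2(2/\epsilon))$.

We also leave open whether $O(\log n)$ bits suffice when headers cannot be rewritten, or when weights are superpolynomial.

## Appendix A: Proof of Lemma 6

Let $\delta_0\ge nW$ be a power of two with $\delta_0\le 2nW$. Put $N=\lceil\log(2r\delta_0)\rceil$ and $\zeta=1/(2rN)$. Start with the depth function of a spanning forest of $H$ rooted at $S$.

We maintain a function $\phi\ge0$ that vanishes on $S$, satisfies (P1), and obeys
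$$\phi(x)\le\phi(y)+\alpha\,d_H(x,y)+\delta\qquad\text{for all }x,y.\tag{3}$$
Initially, $\alpha=1$ and $\delta=\delta_0$. Each iteration replaces $(\alpha,\delta)$ by $(\alpha+\zeta,\delta/2)$. After $N$ iterations, $\alpha=1+1/(2r)$ and $\delta\le1/(2r)$. Distinct nodes have distance at least $1$, so (P2) follows.

For one iteration, put $\alpha'=\alpha+\zeta$ and
$$\phi^*(x)=\min_y\big(\phi(y)+\alpha'd_H(y,x)\big).$$
This function is $\alpha'$-Lipschitz, and $0\le\phi^*\le\phi$. It suffices to approximate it from above within $\delta/2$ while preserving (P1).

If $y$ attains the minimum for $x$, then
$$\phi(y)+\alpha'd_H(y,x)\le\phi(x)\le\phi(y)+\alpha\, d_H(y,x)+\delta,$$
so $d_H(y,x)\le\delta/\zeta$. By (3), all values of $\phi$ on a shortest $y$–$x$ path are within $3\delta/\zeta$ of $\phi(x)$. Put $\omega=16\delta/\zeta$. The path then lies in a *slice* $\{z:b\le\phi(z)<b+\omega\}$ for some multiple $b$ of $\omega/2$. The slices form two families, each consisting of disjoint sets.

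Apply Lemma 5 to each family, with accuracy $\xi=\zeta/32$ and weights $\alpha'w$. Every node $z$ of a slice is a source with offset $\phi(z)-b$. Add $b$ to the resulting depths. Every value obtained for $x$ is at least $\phi^*(x)$. In the slice that contains the path above, the value is at most $\phi^*(x)+\xi\omega=\phi^*(x)+\delta/2$.

Let $\phi'(x)$ be the minimum of $\phi(x)$ and the values obtained for $x$. Then $\phi^*\le\phi'\le\phi^*+\delta/2$, which gives (3) with the new parameters. Also, $\phi'$ vanishes on $S$.

If $\phi'(x)=\phi(x)$, the old parent still satisfies (P1), because $\phi'\le\phi$. Otherwise, the parent of $x$ in the forest attaining the minimum is a neighbor in $H$. Its value there is smaller by $\alpha'$ times the edge weight, so it satisfies (P1).

All numbers are multiples of $\zeta\delta_02^{-N}$ and scale to polynomially bounded integers. We make $2N$ calls with $1/\xi=O(\log n)$, so the total cost is $1$. ∎

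## Appendix B: Proof of Theorem 3

Let $n$ be large, and suppose that all tables and labels have fewer than $b$ bits. We may assume $b\le\log^2n$. Let $\Pi(z,\ell)$ be the first port chosen by a source with table $z$ for the target label $\ell$. Put
$$D=\lceil\sqrt n\,\rceil,\qquad k=\lceil\log^3n\rceil,\qquad h=\Big\lfloor\frac{\log n}{3\log k}\Big\rfloor .$$

**The tree.** Take the complete $k$-ary tree of height $h$, and call its nodes *real*. Add dummy leaves until every inner node has $D$ children, which use the ports $1,\dots,D$. Add further leaves at the root to reach $n$ nodes. Edges from level $t$ to level $t+1$ have weight $2^{h-t}$.

A node on level $t$ has distance less than $2^{h-t+1}$ from each real leaf below it. A wrong first edge adds at least $2^{h-t+1}$ to the route. Stretch $2$ therefore forces the correct first port for these targets.

**The ports.** For a set $A$ of labels, let $A(z,p)=\{\ell\in A:\Pi(z,\ell)=p\}$. Call $p$ *large* for $(A,z)$ if $|A(z,p)|>|A|/\sqrt D$. Fewer than $\sqrt D$ ports are large. A random $k$-subset of $\{1,\dots,D\}$ thus consists only of large ports with probability at most $D^{-k/2}$.

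We construct families $\mathcal A_t$ of label sets with $|\mathcal A_t|\le2^{bt}$. The family $\mathcal A_0$ contains only the set of all labels. For $t<h$, there are at most $2^{bh}<D^{k/2}$ pairs $(A,z)$ with $A\in\mathcal A_t$. By the union bound, some $k$-set $S_t$ of ports contains, for every such pair, a port $p(A,z)$ that is not large. Let $\mathcal A_{t+1}$ consist of the sets $A(z,p(A,z))$. Every real node on level $t$ uses the ports $S_t$ for its real children.

**The bound.** Apply the scheme to this tree and walk down from the root. On level $t$, we hold a set $A_t\in\mathcal A_t$ that contains the labels of all real leaves below the current node. If this node has table $z$, follow the port $p=p(A_t,z)$ and put $A_{t+1}=A_t(z,p)$. The invariant persists because first ports are forced. At the final leaf,
$$1\le|A_h|\le2^bD^{-h/2}.$$
Hence $b\ge\frac h2\log D=\Omega(\log^2n/\log\log n)$. ∎
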